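\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\gt}{\mathfrak t}
\newcommand{\sN}{\mathsf N}
\newcommand{\sm}{\mathsf m}
\newcommand{\st}{\mathsf t}
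\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\tF}{\widetilde F}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\title{\bf Quasicrystalline ground states for open sets\\ of isotropic Landau energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study local free energies of one scalar density which are invariant under
all Euclidean motions. For every non-crystallographic rotational symmetry of
the plane, and for icosahedral symmetry in space, we prove that there is an
open set of such energies whose ground states are analytic quasicrystals.
Minimality holds against all competitors. We also prove that the dodecagonal
stationary solution of the Lifshitz--Petrich equation exists, and is linearly
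stable, on an open set of parameters. The quasipatterns constructed so far
required an exclusion of parameters and were not known to be stable. The small
divisors are controlled by a Ward identity, which gives the self-energy a
favourable sign at the minima of an effective potential.
\end{abstract}

\section{Introduction}\label{sec:1}

Consider the free energy
\begin{equation}\label{eq:F}
\int_{\R^d}\cL(u,\nabla u,\dots,\nabla^m u)\,dx ,
\end{equation}
where $u$ is a scalar density, $d$ is $2$ or $3$, and the Lagrangian $\cL$ is
\emph{isotropic}, that is, invariant under $O(d)$. No direction and no lattice
is singled out. Landau theories of this kind have been used since 1985 to
explain why quasicrystals form \cite{Bak,MT,L+}. A standard example is the
model of Lifshitz and Petrich \cite{LP}, whose gradient flow is, after
rescaling,
\begin{equation}\label{eq:LP}
\partial_t u=\alpha u-\Lambda(\Delta+1)^2(\Delta+q^2)^2u+u^2-u^3,
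\qquad q=2\cos\frac{\pi}{12}.
\end{equation}

The usual analysis keeps finitely many Fourier modes and compares a few
candidate patterns; see \cite{LP,SBL}. It leaves two problems open. The first
is whether a true, stable, quasi-periodic solution lies near the truncated
one. The wave vectors generated by the nonlinearity are dense, so this is a
small divisor problem. The second is whether a quasicrystal can be a true
ground state of \eqref{eq:F}, and remain so when $\cL$ is changed slightly.
The competitors include dislocations, grain boundaries, and periodic
approximants with energy arbitrarily close to that of the quasicrystal. This
is the continuum form of a central question about crystalline order
\cite{R,BL}. On lattices the corresponding question has been studied through
tilings \cite{MR,DRS}.

The rigorous results we know concern existence. For the Swift--Hohenberg
equation, Iooss and Rucklidge \cite{IR} found quasipatterns up to an
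exponentially small error. Braaksma, Iooss and Stolovitch \cite{BIS} found
exact ones by a Nash--Moser scheme, and their method was extended in
\cite{BI,IR2}. These solutions are planar, are obtained after excluding
resonant values of the parameters, and are not shown to be stable.
Time-dependent solutions with quasicrystalline symmetry, icosahedral ones
included, are constructed in \cite{MRRZ}. We know of no earlier proof that
quasicrystals are stable on an open set of isotropic energies.

We answer the second problem in the affirmative, in the plane and in space
(Theorems \ref{thm:1} and \ref{thm:2}), and we solve the first for
\eqref{eq:LP} when $\Lambda$ is large (Theorem \ref{thm:3}).

The main idea comes from the work of Corsi and Gentile \cite{CG} on a
quasi-periodically forced rotator. There a phase is left free by the
unperturbed problem, and a Ward identity equates the self-energy at zero
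momentum with the second derivative of an effective potential for that phase.
One discards, scale by scale, the phases where the self-energy has the wrong
sign, and nothing is discarded at the appropriate extremum of the potential.
Thus neither a non-degeneracy condition nor an exclusion of parameters is
needed. We use this mechanism in a Newton scheme in configuration space, of
the type introduced by Moser \cite{Mo} for minimal foliations. With several
phases there may also be terms linear in the momentum, which spoil the sign.
In \cite{CG2} they are removed by time reversal. Here they are removed by the
point group, as in the elasticity theory of quasicrystals \cite{L+}.

The new ingredient is a form of the Ward identity which holds pointwise on
the space of jets (Lemma \ref{lem:ward}). Its second derivative controls the
small divisors. The identity itself is a calibration, in the sense of the
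classical calculus of variations, and gives global minimality with no analysis
of defects.

\section{Results}\label{sec:2}

A \emph{star} is one of the following sets of unit vectors
$k_1,\dots,k_p\in\R^d$, with a group $G\subset O(d)$.
\begin{itemize}
\item[(a)] $d=2$, $N\ge8$ is even and $p=N/2$.
\item[(b)] $d=2$, $N\ge5$ is odd and $p=N$.
\item[(c)] $d=3$, $p=6$, the $k_j$ lie along the five-fold axes of an
icosahedron, and $G$ is its full symmetry group.
\end{itemize}
In (a) and (b), $k_j=(\cos\frac{2\pi j}N,\sin\frac{2\pi j}N)$ and $G$ is the
symmetry group of the regular $N$-gon with these vertices among its own. The
group $\Gamma=\sum_j\Z k_j$ is dense in $\R^d$. Set $Kx=(k_j\cdot x)_{j\le p}$
and $\T=\R/2\pi\Z$, and let $\T_0$ be the closure of $K\R^d$ in $\T^p$. The
group $G$ acts on $\T_0$ by signed permutations, with $gKx=Kgx$.

The unperturbed patterns are
\begin{equation}\label{eq:pat}
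u(x)=U_0(\theta+KRx,\g),\qquad
U_0(\theta,\g)=\sum_{j=1}^p\cos(\theta_j+\g),
\end{equation}
with $\theta\in\T_0$ and $R\in O(d)$. In case (b) we let $\g\in\T$ be free.
Since $\sum_j\theta_j=0$ on $\T_0$, it cannot be absorbed in $\theta$. For
$N=5$ it is the analogue of the parameter of the generalised Penrose tilings.
In cases (a) and (c) we set $\g=0$, and all terms below which involve a
variation of $\g$ are to be dropped.

Fix $m\ge4p+2$. Let $\cJ^l$ be the space of jets
$j^lu=(u,\nabla u,\dots,\nabla^lu)$, with an $O(d)$-invariant Euclidean norm.
Let $\cM_0\subset\cJ^m$ be the set of jets of the functions \eqref{eq:pat}.
It is a compact analytic submanifold (Lemma \ref{lem:emb}). For a $C^1$ map
$\cB:\cJ^{m-1}\to\R^d$, define the function $\Div\cB$ on $\cJ^m$ by
$(\Div\cB)(j^mu)=\nabla\cdot[\cB(j^{m-1}u)]$.

\begin{hyp}\label{hyp1}
$\cL_0$ is real, isotropic, and extends to a bounded holomorphic function on a
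complex neighbourhood $\cO$ of $\cM_0$. For some $c_0>0$ and all real
$z\in\cO$,
\[
c_0\dist(z,\cM_0)^2\le\cL_0(z)\le c_0^{-1}\dist(z,\cM_0)^2 .
\]
\end{hyp}

The simplest example is $\cL_0=\dist(\cdot,\cM_0)^2$, a continuum version of
the matching rules of a tiling.

\begin{hyp}\label{hyp2}
$\cL:\cJ^m\to\R$ is continuous and isotropic. It extends holomorphically to
$\cO$, where $|\cL-\cL_0|\le\e$. For real $z\notin\cO$ one has
$\cL(z)\ge c_0\dist(z,\cM_0)^2$.
\end{hyp}

For $u\in C^m(\R^d)$ let
$e(u)=\liminf_{L\to\infty}|B_L|^{-1}\int_{B_L}\cL(j^mu)\,dx$, where $B_L$ is
the ball of radius $L$ centred at the origin.

\begin{theorem}\label{thm:1}
Assume Hypotheses \ref{hyp1} and \ref{hyp2}, with $\e$ small enough in terms
of the star, $m$, $\cL_0$, $\cO$ and $c_0$. There exist a number $e_*$, a
non-empty set $S_*$ of values of $\g$ and, for $\g\in S_*$, a number
$\la_\g=1+O(\e^{1/2})$ and an analytic $G$-invariant function
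$U_\g=U_0(\cdot,\g)+O(\e^{1/2})$ on $\T_0$, with the following properties.
Call $\cK$ the set of functions
\[
u(x)=U_\g(\theta+\la_\g KRx),\qquad \theta\in\T_0,\quad\g\in S_*,\quad R\in O(d).
\]
\begin{itemize}
\item[(i)] There is a bounded $C^1$ map $\cB$ such that
$\cL-\Div\cB\ge e_*$ on all of $\cJ^m$, with equality exactly at the jets of
the elements of $\cK$.
\item[(ii)] One has $e(u)\ge e_*$ for every $u\in C^m(\R^d)$, with equality on
$\cK$. If $e(u)=e_*$ and $j^mu$ is almost periodic, then $u\in\cK$. A
stationary random field of class $C^m$ with mean energy density $e_*$ belongs
to $\cK$ almost surely.
\item[(iii)] If $u\in\cK$, every non-zero $C^m$ variation with compact support
strictly increases the energy.
\end{itemize}
\end{theorem}

The elements of $\cK$ have no period, and their Fourier intensities are
invariant under a conjugate of $G$. So every periodic pattern has strictly
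larger energy density. The set $S_*$ consists of the minimum points of an
effective potential, which may be degenerate to any order. Our main result
follows from Theorem \ref{thm:1}.

\begin{theorem}\label{thm:2}
For every star and every $m\ge4p+2$ there is $n_0$ such that, in the space of
isotropic polynomials of degree at most $2n_0$ on $\cJ^m$, the conclusions of
Theorem \ref{thm:1} hold on a non-empty open set.
\end{theorem}

The same method applies to \eqref{eq:LP}. Identify $\R^2$ with $\mathbb C$,
set $\omega=e^{i\pi/6}$, and let
\[
\Sigma=\{\omega^j,\ \omega^j(1+\omega):0\le j<12\},\qquad
A=\frac{4+\sqrt{16+141\alpha}}{141}.
\]

\begin{theorem}\label{thm:3}
There is $\alpha_1>0$ with the following property. For $\alpha$ in any compact
subset of $(-16/141,\alpha_1)$ and for all sufficiently large $\Lambda$,
equation \eqref{eq:LP} has an analytic, quasi-periodic, twelve-fold symmetric
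stationary solution
\[
u(x)=A\sum_{k\in\Sigma}e^{ik\cdot x}+O(\Lambda^{-1}).
\]
The linearisation of \eqref{eq:LP} at $u$ is a non-positive self-adjoint
operator on $L^2(\R^2)$.
\end{theorem}

\begin{rmk}
The Lagrangians of Theorem \ref{thm:2} have high order and high degree. We do
not prove that the solution of Theorem \ref{thm:3} is a global minimiser, and
we make no claim about particle systems or positive temperature.
\end{rmk}

Section \ref{sec:3} introduces the effective potential and states the Ward
identity. In Section \ref{sec:4} we perform one Newton step, assuming that the
self-energy has the right sign. In Section \ref{sec:5} we show that the
assumption holds wherever it is needed. The theorems are proved in Sections
\ref{sec:6} and \ref{sec:7}. The letters $c,C,b$ denote positive constants,
independent of $\e$, of $\Lambda$ and of the step of the iteration.

\section{Families of patterns and the effective potential}\label{sec:3}

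Let $\gt_0\subset\R^p$ be the Lie algebra of $\T_0$. Set
$\gt=\gt_0\oplus\R(1,\dots,1)$ in case (b), and $\gt=\gt_0$ otherwise, so that
$\gt$ is the space of variations of $(\theta,\g)$. The characters of $\T_0$
are the functions $\phi_k$, $k\in\Gamma$, with $\phi_k(Kx)=e^{ik\cdot x}$. We
write $\av\cdot$ for the average over $\T_0$ and fix a norm $\|\cdot\|_\Gamma$
on $\Gamma\otimes\R$.

\begin{lemma}\label{lem:sym}
(i) For some $\tau$ one has $|k|\ge c\|k\|_\Gamma^{-\tau}$ on
$\Gamma\setminus\{0\}$.
(ii) $G$ fixes no non-zero vector of $\R^d$, of $\gt_0$, or of
$\R^d\otimes\mathfrak{so}(d)$. The $G$-equivariant linear maps $\gt_0\to\R^d$
are the multiples of $K^T$.
\end{lemma}

\begin{proof}
A fixed multiple of $|k|^2$ is a non-zero algebraic integer, in a fixed number
field, whose conjugates are $O(\|k\|_\Gamma^2)$. Its norm is at least $1$ in
modulus, which gives (i).

For $d=2$ one has $\Gamma=\Z[e^{2\pi i/N}]$. The rotation by $2\pi/N$ acts on
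$\gt_0$ with the primitive $N$-th roots of unity as simple eigenvalues, and it
acts trivially on $\mathfrak{so}(2)$. For $d=3$ the group contains $-\Id$, and
$\gt_0=\R^6$ is the sum of two inequivalent three-dimensional representations.
In both cases $\R^d$ is absolutely irreducible and occurs once in $\gt_0$.
This gives (ii).
\end{proof}

For $\la$ near $1$ let $\partial_i=\la(K\be_i)\cdot\nabla_\theta$, where
$\be_1,\dots,\be_d$ is the standard basis, and let $\Delta=\sum_i\partial_i^2$.
By (i), $\Delta^{-1}$ acts on functions of zero average with a finite loss of
derivatives, on $\T_0$ and on each of its complex translates. Summing over
repeated indices, every vector field $I=(I^i)$ on $\T_0$ can be written as
\begin{equation}\label{eq:hodge}
I^i=\av{I^i}+\partial_i\Delta^{-1}\partial_lI^l+\partial_l\psi^{il},
\qquad\psi^{il}=\Delta^{-1}(\partial_lI^i-\partial_iI^l)=-\psi^{li}.
\end{equation}

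Let $\cG$ be the finite group acting on the triples $\bp=(\theta,\g,R)$ which
is generated by the maps to $(g\theta,\g,gR)$ with $g\in G$, by the map to
$(-\theta,-\g,-R)$, and by the translations of $(\theta,\g)$ which change none
of the $\theta_j+\g$. It acts freely, and we call $\PP$ the quotient. For
$a\in\gt$ and $M\in\mathfrak{so}(d)\oplus\R\Id$, let $\cT(a,M)$ be the $m$-jet
at $0$ of
\begin{equation}\label{eq:T}
y\mapsto-\sum_j(a_j+k_j\cdot My)\sin(\theta_j+\g+k_j\cdot y).
\end{equation}
Set $m_0=4p$, and denote the truncation of a jet at order $m_0$ by a
superscript $\circ$.

\begin{lemma}\label{lem:emb}
The linear map $\cT^\circ$ is injective. The $m_0$-jet at $0$ of
\eqref{eq:pat} defines an analytic embedding of $\PP$. The tangent space to
$\cM_0$ at $R=\Id$ consists of the $\cT(a,M)$ with $M$ antisymmetric.
\end{lemma}

\begin{proof}
On any line through $0$, the function \eqref{eq:T} solves a linear
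differential equation of order $4p$ with constant coefficients. So does the
difference of two functions \eqref{eq:pat}. These functions therefore vanish
as soon as their $m_0$-jets do. The vectors $\pm k_j$ are distinct and span
$\R^d$. Hence \eqref{eq:T} vanishes only if $a=0$ and $M=0$, and two functions
\eqref{eq:pat} coincide only if their parameters are related by $\cG$.
\end{proof}

A \emph{family} is a pair of real $\cG$-invariant functions $U(\theta,\g)$ and
$\la(\g)$. It defines the patterns and their jets
\[
u_\bp(x)=U(\theta+\la(\g)KRx,\g),\qquad
\iota(\bp)=j^mu_\bp(0),\qquad\cM=\iota(\PP).
\]
Fix a small number $s_0>0$ and a large integer $\ell$, both independent of
$\e$.

\begin{defi}\label{def:adm}
Let $s_0/2\le s\le s_0$, and let $\Omega$ be a possibly empty open subset of
the strip $|{\rm Im}\,\g|<s_0$. A family is \emph{admissible on $(s,\Omega)$}
if it is holomorphic in $\theta$ for $|{\rm Im}\,\theta|<s$, is $C^{10}$ in
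$\g\in\T$, extends holomorphically to $\g\in\Omega$, and the derivatives of
$U-U_0$ and $\la-1$, of order at most $\ell$ in $\theta$ and at most $10$ in
$\g$, are bounded by $\e^{1/2}$ on these sets.
\end{defi}

Let $\pi_0$ send a jet near $\cM_0$ to the point of $\PP$ whose image under
the embedding of Lemma \ref{lem:emb} is nearest to its truncation. The fibres
of $\pi_0$ are affine and transversal to $\cM_0$. For an admissible family set
$\pi=(\pi_0\circ\iota)^{-1}\circ\pi_0$. This map depends only on the
$m_0$-jet, is $O(d)$-equivariant, and satisfies $\pi\circ\iota={\rm id}$.

For a function $v$ on $\T_0$, let $Jv=J_\la v$ be the jet formed by its
derivatives $\partial_{i_1}\cdots\partial_{i_l}v$, $l\le m$. Let $\sN$
multiply the component of order $l$ of a jet by $l$. The energy density is
$\mathcal E(U,\la)=\av{\cL(J_\la U)}$. We write its variations as
$(U+v,\la e^\mu)$, so that the first variation of the jet is
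\[
\dot J=Jv+\mu\,\sN JU .
\]
Let $F=(E,\Pi)$ be the gradient of $\mathcal E$, that is,
$D\mathcal E[(v,\mu)]=F\cdot(v,\mu)=\av{Ev}+\Pi\mu$. Thus $E=0$ is the
Euler--Lagrange equation, and $\Pi=0$ says that the pressure vanishes.

The \emph{effective potential} of the family is
\[
W(\g)=\mathcal E(U(\cdot,\g),\la(\g)).
\]
One has $W'=F\cdot\st$, where $\st=(\partial_\g U,\la'/\la)$. Set
$Y=(\partial_\g U_0,0)$, so that $Y\cdot\st=p/2+O(\e^{1/2})$, and split
\begin{equation}\label{eq:split}
F=\tF+\frac{W'}{Y\cdot\st}\,Y,\qquad \tF\cdot\st=0 .
\end{equation}
Then $\tF=0$ is the range equation and $W'=0$ is the bifurcation equation. We
write $\|\tF(\g)\|$ for the largest of the sup norms, on the strip, of the
$\theta$-derivatives of $\tF$ up to order $\ell$.

The next lemma is the Ward identity. It is proved in Appendix \ref{app:a}.

\begin{lemma}\label{lem:ward}
There is a neighbourhood of $\cM_0$ on which, for every admissible family,
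\begin{equation}\label{eq:ward}
\cL(z)=\Div\cB(z)+W(\g)+\cR(\bp)[z-\iota(\bp)]+\cQ(z),
\qquad\bp=(\theta,\g,R)=\pi(z),
\end{equation}
where $\cR(\bp)$ is a linear form on $\cJ^m$ and the following hold.
\begin{itemize}
\item[(i)] $\cB$ depends only on the $(m-1)$-jet, and
$\|\cB\|_{C^3}+\|\cQ-\cL_0\|_{C^2}\le C\e^{1/2}$.
\item[(ii)] $\cQ$ and $D\cQ$ vanish on $\cM$.
\item[(iii)] $\cR=W'\cR_1+\cR_2$, where $\|\cR_1\|_{C^1}\le C$,
$|\cR_2|\le C\|\tF(\g)\|$ and
$|D\cR_2|\le C(\|\tF(\g)\|+\|\partial_\g\tF(\g)\|)$.
\end{itemize}
At the points of $\cM$ with $R=\Id$, the forms $\cR_1$, $\cR_2$, $D^2\cQ$ and
the derivatives of $\pi$ extend holomorphically to the domain of
admissibility, with the same bounds.
\end{lemma}

Along $\cM$ define the linear forms $\sigma=D(\g\circ\pi)$ and
$\rho=\cR_1\circ(\Id-D\iota\,D\pi)$. The latter vanishes on $T\cM$. For a
number $\sm$, and two variations with jets $\dot J,\dot J'$, set
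\begin{equation}\label{eq:A}
\A_\sm=\av{D^2\cQ[\dot J,\dot J']}
+\sm\,\av{\sigma[\dot J]\sigma[\dot J']+\sigma[\dot J]\rho[\dot J']
+\rho[\dot J]\sigma[\dot J']}.
\end{equation}

\begin{lemma}\label{lem:hess}
The form $D^2\mathcal E-\A_{W''}$ is the average of a bilinear form in
$(Jv,\mu)$ and $(Jv',\mu')$ whose coefficients are bounded by
$C(|W'|+\|\tF\|+\|\partial_\g\tF\|)$.
\end{lemma}

\begin{proof}
Evaluate \eqref{eq:ward} at the jet of $(U+v,\la e^\mu)$ and average. The
divergence drops out. Now differentiate twice at $(v,\mu)=0$. By (ii), $\cQ$
gives the first term of \eqref{eq:A}. The second derivatives of
$W(\g\circ\pi)$ and of the term with $W'\cR_1$ contain $W''$ exactly as in
\eqref{eq:A}. Every other term contains a factor $W'$, $\cR_2$ or $D\cR_2$.
\end{proof}

\begin{rmk}
Since $D^2\cQ$ vanishes on $T\cM$, Lemma \ref{lem:hess} says that the
self-energy at zero momentum is $W''$ in the direction of $\g$, and is zero in
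the directions of $\theta$. This is the counterpart of Lemma 4.8 of \cite{CG}.
\end{rmk}

\section{Convergence of the iteration: part 1}\label{sec:4}

Where $W''<0$ the self-energy may cancel a small divisor. In this section we
exclude that possibility by assumption.

\begin{defi}\label{def:p1}
Let $S\subset\T$ be $\cG$-invariant and let $\Omega$ be its complex
$r$-neighbourhood. A family has \emph{property 1 on $\Omega$} if
$|W'|\le4r$ and $\dist(W'',[0,\infty))\le4r$ there.
\end{defi}

We first separate the phase modes. Fix $\kappa>0$ smaller than half the
minimal distance between the vectors $\pm k_j$. A function on $\T_0$ is
\emph{slow} if it contains only modes with $|k|\le\kappa$. Choose a set of
indices $\mathcal I$ such that $a\mapsto(a_j)_{j\in\mathcal I}$ is an
isomorphism from $\gt$ onto $\R^{\mathcal I}$. Let $X$ be the gradient of $U$
with respect to $(\theta,\g)$, and write
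\begin{equation}\label{eq:dec}
v=\xi+w\cdot X .
\end{equation}
Here $w$ is slow, with values in $\gt\otimes\mathbb C$, and $\xi$ has no modes
within distance $\kappa$ of the $k_j$, $j\in\mathcal I$. Every $v\in L^2$ has
a unique such decomposition. Indeed, the map sending $w$ to the part of
$w\cdot X$ carried by those modes is an isomorphism for $U=U_0$, hence also
for $U$ near $U_0$.

Call $\chi$ the $\g$-component of $w$ and set $\nu=\mu-(\la'/\la)\chi$. Then
$\dot J=D\iota[w]+\zeta$, where
\begin{equation}\label{eq:zeta}
\zeta=J\xi+\big(J(w\cdot X)-w\cdot JX\big)+\nu\,\sN JU .
\end{equation}
Only derivatives of $w$ occur in the bracket. As $w$ is slow,
$\|\zeta\|\le C(\|J\xi\|+\|\partial w\|+\|\nu\|)$. Norms without an index in
the next two proofs are those of $L^2(\T_0)$.

\begin{lemma}\label{lem:coer}
Take $U=U_0$, $\la=1$ and $\g$ real. For $\xi,w$ as above and any
$\nu\in L^2$,
\[
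\av{D^2\cL_0[\zeta,\bar\zeta]}\ge c\,(\|J\xi\|^2+\|\partial w\|^2+\|\nu\|^2).
\]
\end{lemma}

\begin{proof}
We may assume that $\xi,w,\nu$ are trigonometric polynomials. Let $\Xi$ be the
pointwise distance from $\zeta$ to the complexified tangent space of $\cM_0$.
By Hypothesis \ref{hyp1} the left-hand side is at least $c\|\Xi\|^2$.

Let $H$ be a left inverse of $\cT^\circ$, smooth in $(\theta,\g)$. Set
$(a,M)=H(Jv)^\circ$ and $Z=Jv-\cT(a,M)$, so that $HZ^\circ=0$. Modulo tangent
vectors, $\zeta$ equals $Jv+\cT(0,\nu\Id)$. Hence
\[
|Z|+|\nu+d^{-1}{\rm tr}\,M|\le C\,\Xi .
\]
Let $\mathsf S_i$ send the $m$-jet of a function to the $m_0$-jet of its
$i$-th derivative. Differentiating \eqref{eq:T} we find
\[
\mathsf S_iZ=\partial_iZ^\circ+\cT^\circ(\partial_ia-KM\be_i,\partial_iM).
\]
Apply $H$ and use $H\partial_iZ^\circ=-(\partial_iH)Z^\circ$. This gives
$|\partial a-KM|\le C\Xi$.

The Fourier coefficient of $\partial a$ at $k$ is a matrix which vanishes on
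the hyperplane $k^\perp$. A matrix in $\mathfrak{so}(d)\oplus\R\Id$, or in its
complexification, is determined by its restriction to any real hyperplane.
Therefore $\|M\|+\|\partial a\|\le C\|\Xi\|$, and so
\[
\|\nu\|+\|\partial a\|+\|Jv-a\cdot JX\|\le C\|\Xi\| .
\]
Let $a^\flat$ be the slow part of $a$. Then
$\|a-a^\flat\|\le\kappa^{-1}\|\partial a\|$, so that
$\|\xi+(w-a^\flat)\cdot X\|\le C\|\Xi\|$. The modes near the $k_j$,
$j\in\mathcal I$, give $\|w-a^\flat\|\le C\|\Xi\|$. It follows that
$\|\partial w\|\le C\|\Xi\|$ and $\|Jv-w\cdot JX\|\le C\|\Xi\|$. These two
bounds give the one for $J\xi$.
\end{proof}

\begin{lemma}\label{lem:step}
Let the family be admissible on $(s,\Omega)$ and have property 1 on $\Omega$,
with $r$ small enough. Suppose that $|\tF|\le\eta\le r^2$ on this domain, and
let $0<\delta\le s-s_0/2$. Then there is a real $\cG$-invariant pair
$(v,\mu)$, holomorphic for $|{\rm Im}\,\theta|<s-\delta$ and
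$\dist(\g,S)<r/2$, such that on this domain
\[
|v|+|\mu|\le C\delta^{-b}\eta,\qquad
|DF[(v,\mu)]+\tF|\le C\delta^{-b}r\eta .
\]
\end{lemma}

\begin{proof}
Set $\sm=W''+12r$. By property 1, ${\rm Re}\,\sm\ge|\sm|/2\ge r$. Moreover
$|\sm|$ is small. Consider the triples $z=(\xi,w,\mu)$ in which the
$\gt_0$-component of $w$ has zero average. Let $\mathcal Z$ be their
completion in the norm
\[
\|z\|^2=\|J_1\xi\|^2+\|\partial w\|^2+\|\nu\|^2+|\sm|\,\|\chi\|^2,
\]
where derivatives are taken with $\la=1$. As a topological vector space,
$\mathcal Z$ is independent of $\g$ and invariant under translations of
$\T_0$.

Evaluate the coefficients of $\A_\sm$ and $\tF$ at $\theta+\vartheta$, where
$|{\rm Im}\,\vartheta|<s-\delta/3$. In \eqref{eq:A} we may replace $\dot J$ by
$\zeta$ inside $D^2\cQ$ and $\rho$, and
$\sigma[\dot J]=\chi+\sigma[\zeta]$. Thus
\[
\A_\sm(z,z')=\av{D^2\cQ[\zeta,\zeta']}
+\sm\av{\chi\chi'+O(|\chi||\zeta'|+|\zeta||\chi'|+|\zeta||\zeta'|)} .
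\]
The coefficients of $D^2\cQ$ and of \eqref{eq:zeta} differ by
$O(\e^{1/2}+s_0)$ from those of Lemma \ref{lem:coer}, taken at the real parts
of $\vartheta$ and $\g$. Also ${\rm Im}(\la'/\la)=O(r)$, so that the function
$\nu$ associated with $\bar z$ is $\bar\nu+O(r|\chi|)$, and
$r\|\chi\|\le r^{1/2}\|z\|$. Hence $\A_\sm(z,\bar z')$ is bounded on
$\mathcal Z$ and, if $s_0$, $\e$ and $r$ are small,
\begin{equation}\label{eq:pos}
{\rm Re}\,\A_\sm(z,\bar z)\ge c\|z\|^2 .
\end{equation}

Write $\tF=(\widetilde E,\Pi)$. The $\gt_0$-component of
$\av{\widetilde EX}$ is $G$-invariant, so it vanishes by Lemma \ref{lem:sym}.
Together with $\tF\cdot\st=0$ this gives
\[
\tF\cdot(v',\mu')=\av{\widetilde E\xi'}
+\av{(\widetilde EX-\av{\widetilde EX})\cdot w'}+\Pi\av{\nu'} .
\]
By Lemma \ref{lem:sym}(i) and Cauchy's estimates, this functional has norm at
most $C\delta^{-b}\eta$. The Lax--Milgram lemma now gives a unique
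$z_\vartheta\in\mathcal Z$ with
\begin{equation}\label{eq:LM}
\A_\sm(z_\vartheta,\bar z')=-\tF\cdot\bar z'\quad\text{for all }z'\in\mathcal Z,
\qquad\|z_\vartheta\|\le C\delta^{-b}\eta .
\end{equation}
Test \eqref{eq:LM} with the variation $\st$, for which $\zeta'=0$ and
$\chi'=1$. We get $\sm\av{\chi+\sigma[\zeta]+\rho[\zeta]}=0$. Hence
$\av\chi$, and then $\mu=\av\nu+(\la'/\la)\av\chi$, are
$O(\delta^{-b}\eta)$, with no loss of a factor $\sm^{-1}$.

The solution is holomorphic in $(\vartheta,\g)$. For real $\vartheta$ it is a
translate of $z_0$. So the Fourier coefficients of $z_\vartheta$ are those of
$z_0$ times $\phi_k(\vartheta)$, and \eqref{eq:LM} shows that the latter decay
exponentially. We recover $w$ from $\partial w$ and $\av\chi$ by Lemma
\ref{lem:sym}(i). This proves the first bound, on the strip of width
$s-2\delta/3$.

Both sides of \eqref{eq:LM} vanish on the variations $w'\cdot X$ with constant
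$w'\in\gt_0$. By the conjugate of \eqref{eq:dec}, the equation therefore holds
against every variation $(v',\mu')$. So the operator associated with $\A_\sm$
sends $(v,\mu)$ to $-\tF$. By Lemma \ref{lem:hess}, property 1 and the bound
$\|\partial_\g\tF\|\le C\delta^{-b}\eta/r$, this operator differs from $DF$ by
a differential operator with coefficients $O(\delta^{-b}r)$. The second bound
follows.

Finally, the linear equation is real and $\cG$-equivariant. We may thus
average $(v,\mu)$ over $\cG$ and over complex conjugation.
\end{proof}

\section{Convergence of the iteration: part 2}\label{sec:5}

We now show that property 1 holds near the minima of $W$, and that the
corrections can be switched off everywhere else.

\begin{lemma}\label{lem:sign}
Let $S=\{\g\in\T:W(\g)\le\min W+r^3\}$, with $r$ small, and let $\Omega$ be
its complex $r$-neighbourhood. A family which is admissible on $(s,\Omega)$
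has property 1 on $\Omega$.
\end{lemma}

\begin{proof}
Admissibility gives $|W''|,|W'''|\le C\e^{1/2}\le1$. For $\g\in S$,
\[
0\le W(\g\pm r)-\min W\le r^3\pm rW'(\g)+\tfrac12r^2W''(\g)+\tfrac16r^3 .
\]
Hence $W''(\g)\ge-3r$ and $|W'(\g)|\le r$. Moving $\g$ by less than $r$
changes $W'$ and $W''$ by at most $r$.
\end{proof}

\begin{lemma}\label{lem:limit}
There is a family, admissible on $(s_0/2,\emptyset)$, such that for all
$\g\in\T$
\begin{equation}\label{eq:flat}
\|\tF(\g)\|^2+W'(\g)^2\le C\e^{1/2}\,\big(W(\g)-\min W\big).
\end{equation}
\end{lemma}

\begin{proof}
Start from $(U_0,1)$. Since $D\cL_0$ vanishes on $\cM_0$, one has
$|\tF_0|\le\eta_0:=C\e$ on a fixed complex domain. Set
\[
\eta_{n+1}=\eta_n^{81/80},\qquad r_n=\eta_n^{1/40},\qquad
\delta_n=2^{-n-4}s_0,\qquad s_{n+1}=s_n-2\delta_n .
\]
For small $\e$, any fixed power of $\delta_n^{-1}$ is smaller than
$\eta_n^{-1/200}$ for all $n$, and $r_{n+1}\le r_n/4$. Given the $n$-th
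family, let $S_n$ and $\Omega_n$ be the sets of Lemma \ref{lem:sign} with
$r=r_n$. Note that $S_0=\T$, because $W_0=O(\e)$.

Assume inductively that the $n$-th family is admissible on $(s_n,\Omega_n)$
and that $|\tF_n|\le\eta_n$ there. Lemmas \ref{lem:sign} and \ref{lem:step}
give a pair $(v_n,\mu_n)$. Choose an invariant cut-off function
$\varphi_n(\g)$ which equals $1$ within distance $r_n/4$ of $S_n$, vanishes
beyond distance $r_n/3$, and has $j$-th derivative $O(r_n^{-j})$. Set
\[
U_{n+1}=U_n+\varphi_nv_n,\qquad\la_{n+1}=\la_ne^{\varphi_n\mu_n}.
\]
By Cauchy's estimates the increments, with all the derivatives of Definition
\ref{def:adm}, are at most $C\delta_n^{-b}r_n^{-10}\eta_n\le\eta_n^{2/3}$. In
particular $|W_{n+1}-W_n|\le C\eta_n^{2/3}$, which is much smaller than
$r_n^3$. It follows that $S_{n+1}\subset S_n$. Thus $\varphi_n=1$ at the real
points of $\Omega_{n+1}$, and the new family extends holomorphically to
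$\Omega_{n+1}$. It is admissible, since $\sum_n\eta_n^{2/3}\le\e^{1/2}$.

On $(s_{n+1},\Omega_{n+1})$, Lemma \ref{lem:step} and \eqref{eq:split} show
that $F_{n+1}$ is a multiple of $Y$ plus an error
$O(\delta_n^{-b}r_n\eta_n)$. The projection defining $\tF_{n+1}$ is bounded
and annihilates $Y$. Hence $|\tF_{n+1}|\le\eta_{n+1}$, and the induction is
complete.

The families converge to an admissible one. On the strip of width $s_0/2$ we
have $|W-W_n|+\|\tF-\tF_n\|\le C\eta_n^{2/3}$. If $\g$ belongs to every $S_n$,
then $\tF(\g)=0$. If $\g\in S_n\setminus S_{n+1}$, then
\[
\|\tF(\g)\|\le C\eta_n^{2/3},\qquad
W(\g)-\min W\ge\tfrac12r_{n+1}^3\ge\tfrac12\eta_n^{1/10}.
\]
This proves the bound on $\tF$. Finally $W-\min W$ is a non-negative function
on the circle, so $W'^2\le2\|W''\|_\infty(W-\min W)$.
\end{proof}

\begin{rmk}
By \eqref{eq:flat}, the range and bifurcation equations both hold at every
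minimum point of $W$. Elsewhere the patterns need not be solutions. What
matters is that their error is dominated by their excess of energy.
\end{rmk}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:6}

Take the family of Lemma \ref{lem:limit}. Set $e_*=\min W$ and
$S_*=\{W=e_*\}$, and let $U_\g=U(\cdot,\g)$ and $\la_\g=\la(\g)$.

Let $z$ be close to $\cM_0$ and set $Z=z-\iota(\pi z)$. The points $z$ and
$\iota(\pi z)$ lie in the same affine fibre of $\pi_0$. Along this fibre
$D^2\cL_0$ is positive definite. So Lemma \ref{lem:ward}(i) and (ii) give
$\cQ(z)\ge c|Z|^2$. By Lemma \ref{lem:ward}(iii) and \eqref{eq:flat},
\[
|\cR[Z]|\le\tfrac12(W-e_*)+C\e^{1/2}|Z|^2 .
\]
Therefore, on a neighbourhood $\mathcal N$ of $\cM_0$ which does not depend on
$\e$,
\begin{equation}\label{eq:cal}
\cL-\Div\cB-e_*\ge\tfrac12(W-e_*)+c|Z|^2 .
\end{equation}
By \eqref{eq:ward}, the left-hand side vanishes when $Z=0$ and $W=e_*$.

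Shrink $\mathcal N$ if necessary, and multiply $\cB$ by a fixed compactly
supported function of the $(m-1)$-jet which equals $1$ on the projection of
$\mathcal N$. Then $\cB$ is defined everywhere and
$|\Div\cB(z)|\le C\e^{1/2}(1+|z|)$. Outside $\mathcal N$ one has
$\cL(z)\ge c(1+|z|^2)$, while $e_*=O(\e^{1/2})$. So $\cL-\Div\cB>e_*$ there.
This proves (i).

Suppose now that $\cL-\Div\cB=e_*$ at $j^mu(x)$ for every $x$. The map
$\bp(x)=\pi(j^mu(x))$ is $C^1$, because $\pi$ involves only the $m_0$-jet. Its
derivatives at $x$ are determined by $j^mu(x)=\iota(\bp(x))$. Hence it solves
the same ordinary differential equations as the corresponding map for
$u_{\bp(0)}$. By uniqueness, $u=u_{\bp(0)}\in\cK$.

The integral of $\Div\cB$ over $B_L$ is $O(L^{d-1})$. Thus $e(u)\ge e_*$ for
all $u$, with equality on $\cK$. A non-negative almost periodic function with
zero mean vanishes identically, and so does, almost surely, a continuous
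non-negative stationary field with zero expectation. Together with the
previous paragraph this proves (ii). A compactly supported variation $v$ does
not change the integral of $\Div\cB$. So it cannot lower the energy of
$u\in\cK$. If it leaves the energy unchanged, then $u+v\in\cK$, and $v=0$ by
analyticity. This proves (iii) and Theorem \ref{thm:1}.

\medskip
For Theorem \ref{thm:2} take $\cL_0=\dist(\cdot,\cM_0)^2$ and $c_0=1/2$.
Choose $L$ with $\cM_0\subset\{|z|<L/3\}$. Let $f$ be a continuous isotropic
function with compact support which equals $\cL_0$ for $|z|\le2L$. Its
convolutions with narrow Gaussians are entire and isotropic, and converge to
$f$ uniformly on real jets. Since $f$ is analytic near $\cM_0$, a shift of the
contour near ${\rm Re}\,z$ shows that they also converge uniformly on a small
complex neighbourhood $\cO\subset\{|z|<L/2\}$ of $\cM_0$.

Passing to Taylor polynomials, we get an isotropic polynomial $f_1$ as close
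as we wish to $\cL_0$, both on $\cO$ and on the real ball $|z|\le2L$. For
large $n_0$ the polynomial $(z\cdot z/L^2)^{n_0}$ is as small as we wish on
$\cO$, and it dominates $|f_1|+\cL_0$ for real $|z|\ge2L$. Hence
$f_1+(z\cdot z/L^2)^{n_0}$ satisfies Hypothesis \ref{hyp2}, and so do all
nearby isotropic polynomials of degree at most $2n_0$. \qed

\section{Proof of Theorem \ref{thm:3}}\label{sec:7}

Here $\Gamma=\Z[\omega]$, $\T_0$ and $G$ are those of the star (a) with
$N=12$, and $\la=1$. Set
\[
P=(\Delta+1)(\Delta+q^2),\qquad
V(u)=-\tfrac\alpha2u^2-\tfrac13u^3+\tfrac14u^4,\qquad
U_*=A\sum_{k\in\Sigma}\phi_k .
\]
We have to solve $E(U):=\Lambda P^2U+V'(U)=0$. The symbol $P(k)$ vanishes on
the union $\mathcal C$ of the circles of radii $1$ and $q$. The amplitude $A$
is that of the truncated theory of \cite{LP}, and the link between dodecagonal
patterns and the root system $D_4$ is classical \cite{BJKS}.

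\begin{lemma}\label{lem:D4}
(i) $\Gamma\cap\mathcal C=\Sigma$. If $l\in\Sigma$, $k\in\mathcal C$ and
$k+l\in\mathcal C$, then $k\in\Sigma$.

(ii) $V'(U_*)$ has no modes in $\Sigma$.

(iii) For $k,l\in\Sigma$ let $H_{kl}$ be the Fourier coefficient of $V''(U_*)$
at $k-l$. If $-16/141<\alpha<208/867$, the matrix $H$ is non-negative, and its
kernel consists of the restrictions to $\Sigma$ of the additive functions on
$\Gamma$.
\end{lemma}

\begin{proof}
Let $k\mapsto k'$ be the automorphism $\omega\mapsto\omega^5$. The quadratic
form $(1-3^{-1/2})|k|^2+(1+3^{-1/2})|k'|^2$ makes $\Gamma$ an even lattice of
rank four: the scalar products of $1$ with $1,\omega,\omega^2,\omega^3$ are
$2,-1,1,0$. The form equals $2$ on $\Gamma\cap\mathcal C$, since
$q^2=2+\sqrt3$. The only root system of such a lattice with at least $24$
elements is $D_4$, which has exactly $24$. So $\Gamma\cap\mathcal C=\Sigma$ is
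of type $D_4$. Each root $l$ has eight roots $k$ with $k+l\in\Sigma$, while
$\mathcal C$ meets $\mathcal C-l$ in at most eight points. This proves (i).

A root has scalar product $j=2,1,0,-1,-2$ with $1,8,6,8,1$ roots respectively.
Let $T_j$ be the corresponding adjacency matrices. In these five cases, $k-l$
is an ordered sum of two roots in $24,8,6,2,1$ ways. Hence the coefficient of
$V'(U_*)$ at a root is $A(-\alpha-8A+141A^2)=0$, which is (ii), and
\[
H=-\alpha-2AT_1+3A^2(24+8T_1+6T_0+2T_{-1}+T_{-2}).
\]
The twelve axes of $D_4$ form three orthogonal frames. On even functions,
$T_1=T_{-1}$ is thus the adjacency matrix of the complete tripartite graph
$K_{4,4,4}$. The pair $(T_1,T_0)$ has eigenvalues $(8,6)$, $(-4,6)$, $(0,-2)$,
with multiplicities $1,2,9$. On odd functions $T_0=0$ and $T_{-1}=-T_1$, and
the Gram matrix $4+2T_1$ is $12$ times the projection on additive functions.
So $T_1$ has eigenvalues $4$ and $-2$, with multiplicities $4$ and $8$.
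Substituting $\alpha=141A^2-8A$, the eigenvalues of $H$ are, in this order,
\[
282A^2-8A,\qquad16A-78A^2,\qquad8A-102A^2,\qquad0,\qquad12A-108A^2 .
\]
All but the fourth are positive for $4/141<A<4/51$. This is the stated range
of $\alpha$.
\end{proof}

We use \eqref{eq:dec} again, with $X=\nabla_\theta U$. Now \emph{slow} means
$|h|\le\Lambda^{-1/2}$, and $\xi$ has no modes $k+h$ with $h$ slow and $k$ in
a fixed subset $\mathcal I\subset\Sigma$ which is a basis of
$\Gamma\otimes\R$. For $z=(\xi,w)$ set
$\|z\|^2=\|\xi\|^2+\Lambda\|P\xi\|^2+\Lambda\|\partial w\|^2$.

\begin{lemma}\label{lem:coerLP}
There is $\alpha_1>0$ such that, for $\alpha$ in a compact subset of
$(-16/141,\alpha_1)$ and $\Lambda$ large, one has, with
$X_*=\nabla_\theta U_*$,
\[
\Lambda\|P(\xi+w\cdot X_*)\|^2+\av{V''(U_*)|\xi|^2}\ge c\|z\|^2 .
\]
The same inequality holds on $\R^2$, with integrals in place of averages.
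\end{lemma}

\begin{proof}
First, $\|U_*\xi\|\ge cA\|\xi\|$ if $\xi$ has modes only in $|k|\le3$. To see
this, choose a linear function on $\R^2$ with a unique maximum point $k_0$ on
$\Sigma$. Then $\widehat{U_*\xi}(k+k_0)$ equals $A\hat\xi(k)$ plus a sum of
values of $A\hat\xi$ at points where the linear function is larger by a fixed
amount. The claim follows by descending induction over finitely many strips.
Fix $0<\alpha_1<208/867$ such that $3\|U_*\xi\|^2\ge2\alpha_1\|\xi\|^2$ for
these $\xi$.

Choose $\varrho>0$ small and then $\varrho'>0$ much smaller. Split
$\xi=\xi_1+\xi_2+\xi_3$. Here $\xi_1$ carries the modes within distance
$\varrho$ of $\Sigma$, and $\xi_2$ carries the other modes with
$|P(k)|\le\varrho'$. The term $\Lambda\|P\xi_3\|^2$ absorbs, for large
$\Lambda$, all other terms which contain $\xi_3$, up to a small multiple of
$\|\xi\|^2$. By the first statement of Lemma \ref{lem:D4}(i), $V''(U_*)$ does
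not couple $\xi_1$ to $\xi_2$. By the second, $\av{U_*|\xi_2|^2}=0$. Hence
$\av{V''(U_*)|\xi_2|^2}\ge\alpha_1\|\xi_2\|^2$.

It remains to consider $\xi_1$ and $w$. For $|h|\le\varrho$, let $x_k$ and
$y_k$ be the coefficients of $\xi$ and $w\cdot X_*$ at $k+h$, $k\in\Sigma$.
Then $y\in\ker H$, $|y|$ is comparable with $|\hat w(h)|$, and the
contribution of $h$ is
\[
\bar x\cdot Hx+\Lambda\sum_{k\in\Sigma}P(k+h)^2|x_k+y_k|^2 .
\]
The directions of the roots are $15$ degrees apart. So $|P(k+h)|\ge c|h|$ for
all $k\in\Sigma$, with the possible exception of one pair $\pm k$. The other
roots span $\Gamma\otimes\R$, so the values at these roots control any element
of $\ker H$.

If $h$ is slow, $x$ vanishes on $\mathcal I$. Then $\bar x\cdot Hx\ge c|x|^2$.
Since $\Lambda P(k+h)^2\le C$, the sum controls $\Lambda|h|^2|y|^2$ up to
$C|x|^2$. If $h$ is not slow, then $y=0$ and the sum controls $x_k$ at the
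non-exceptional roots. As $\bar x\cdot Hx$ controls the distance from $x$ to
$\ker H$, we again control $|x|^2$. Summing or integrating over $h$ completes
the proof.
\end{proof}

Let $U$ be real, $G$-invariant and holomorphic on a strip of width at most
$s_0$, where $U-U_*$ and its derivatives up to order $\ell$ are bounded by
$\Lambda^{-3/4}$. Write
$\cH(v,v')=\Lambda\av{Pv\,Pv'}+\av{V''(U)vv'}$ for the second variation. Let
$X_a$ be the components of $X$, and set
$\Psi_a=\Lambda PX_a=O(\Lambda^{1/4})$. The Ward identity is now obtained by
differentiating $E$ in $\theta$:
\[
P\Psi_a+V''(U)X_a=E_a:=\partial_{\theta_a}E .
\]
For a scalar function $w$ it gives
\begin{equation}\label{eq:wardLP}
\cH(wX_a,v')=\Lambda\av{Pv'\,[P,w]X_a}-\av{\Psi_a\,[P,w]v'}+\av{wE_av'} .
\end{equation}

Take $v'=w'X_{a'}$ in \eqref{eq:wardLP} and integrate by parts. Besides
$\Lambda\av{[P,w]X_a\,[P,w']X_{a'}}$ and the last term, we obtain terms with
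coefficients $O(\Lambda^{1/4})$ in which both $w$ and $w'$ are differentiated,
and one term $\av{w'I^i\partial_iw}$ with $I=O(\Lambda^{1/4})$. Setting $w'=1$
and using the symmetry of $\cH$, we find
$\partial_iI^i=X_{a'}E_a-X_aE_{a'}$. As $U$ is even and $P$ contains only
derivatives of even order, $I$ is odd, so $\av I=0$. By \eqref{eq:hodge},
\[
\av{w'I^i\partial_iw}=-\av{\psi^{il}\partial_iw\,\partial_lw'}
+\av{w'\,\partial_iw\,\partial_i\Delta^{-1}(X_{a'}E_a-X_aE_{a'})}.
\]
Consequently $\cH(v,v')=\A(z,z')+\mathbb E(z,z')$. The form $\mathbb E$
collects the terms which contain $E$. The form $\A$ contains $w$ and $w'$ only
through their derivatives, and
\begin{align*}
\A(z,z')={}&\Lambda\av{(P\xi+[P,w]\cdot X)(P\xi'+[P,w']\cdot X)}\\
&+\av{V''(U)\xi\xi'}+O(\Lambda^{-1/4})\|z\|\,\|z'\| .
\end{align*}
Since $PX_*=0$, Lemma \ref{lem:coerLP} shows that $\A$ satisfies
\eqref{eq:pos}, uniformly in $\Lambda$ and on all translates of $\T_0$ in the
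strip, provided $s_0$ is small.

Suppose $|E|\le\eta$. We have $\av{EX}=0$ by Lemma \ref{lem:sym}. As in the
proof of Lemma \ref{lem:step}, we solve $\A(z,\bar z')=-\av{E\bar v'}$ and get
$|v|\le C\delta^{-b}\eta$ on a strip narrower by $\delta$. The decomposition
\eqref{eq:dec} is bounded in $L^2$ on each translate, and the coefficients of
$\mathbb E$ are $O(\delta^{-b}\eta)$. Hence
$|DE[v]+E|\le C\delta^{-b}\eta^2$. We make $v$ real and $G$-invariant by
averaging. The nonlinear part of $E$ does not contain $\Lambda$, so
$|E(U+v)|\le C\delta^{-b}\eta^2$.

By Lemma \ref{lem:D4}(i) and (ii), there is an invariant trigonometric
polynomial $U_1$ with $P^2U_1=-V'(U_*)$. Then
$E(U_*+U_1/\Lambda)=O(\Lambda^{-1})$. Starting from this function, the
iteration with the losses $\delta_n$ of Section \ref{sec:5} converges for
large $\Lambda$. Its limit is a solution $U=U_*+O(\Lambda^{-1})$, and we set
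$u(x)=U(Kx)$.

For this solution $E=0$. The decomposition \eqref{eq:dec} and the computation
above hold verbatim for $v\in H^4(\R^2)$, with integrals in place of averages.
The second part of Lemma \ref{lem:coerLP} gives
$\cH(v,\bar v)=\A(z,\bar z)\ge c\|z\|^2\ge0$. \qed

\appendix
\section{Proof of Lemma \ref{lem:ward}}\label{app:a}

Translations act on the patterns $u_\bp$ through the vector fields
$\partial_i=\la(KR\be_i)\cdot\nabla_\theta$ on $\PP$. Formula \eqref{eq:hodge}
applies on each torus with fixed $(\g,R)$. All the constructions below commute
with $\cG$ and with $O(d)$. We remove in turn the value and the differential
of $\cL$ along $\cM$.

\medskip\noindent{\bf 1.}
Set $\beta^i=\partial_i\Delta^{-1}(\cL\circ\iota-W)$ and
\[
\cL_1=\cL-W(\g\circ\pi)-\Div(\beta\circ\pi).
\]
Then $\cL_1$ vanishes on $\cM$. Let $F_1=(E_1,\Pi_1)$ be the gradient of
$\av{\cL_1(J_\la U)}$ at the given family. A divergence does not contribute,
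and $\g\circ\pi$ is constant along each pattern. So $F_1=F-W'F_\g$, where
$F_\g$ is the gradient of $\av{\g\circ\pi(J_\la U)}$. By \eqref{eq:split},
\begin{equation}\label{eq:F1}
F_1=\tF+W'\big(Y/(Y\cdot\st)-F_\g\big).
\end{equation}

\noindent{\bf 2.}
Integrating by parts along $u=u_\bp$ we get, for every function $v$,
\begin{equation}\label{eq:green}
D\cL_1[j^mv]=\partial_i\big(b^i[v]\big)+\cR[v],
\end{equation}
where $\cR[v]=E_1v$ and $b^i$ is a linear form on $(m-1)$-jets, depending on
the point of $\PP$. We shall modify $b$ and $\cR$, keeping \eqref{eq:green},
until $b$ vanishes on $T\cM$.

A tangent vector to $\PP$ at $\bp$ gives a function $v$, the derivative of
$u_\bp$ in that direction. Its jet is tangent to $\cM$ at every $x$, so the
left-hand side of \eqref{eq:green} vanishes for it. Let $\Theta^B[v]$ be the
components of $D\pi[j^mv]$ with respect to $d\theta$, $d\g$ and $dR\,R^{-1}$,
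and let $\mathbf v_B$ be the dual tangent vectors. For a function $v$ arising
from a tangent vector, the components along $\g$ and $R$ are constant in $x$.
If they vanish, the components along $\theta$ are constant too.

\medskip\noindent{\bf 3.}
Let $B$ run over the directions of $\theta$, and set $I_B=b[\mathbf v_B]$. By
\eqref{eq:green}, $\partial_iI_B^i=-\cR[\mathbf v_B]$. At $R=\Id$ the averages
$\av{I_B}$ form a $G$-equivariant map $\gt_0\to\R^d$. By Lemma \ref{lem:sym}
this map is determined by its trace $\av{b^i[\partial_iu]}$. To compute the
trace, insert $v=x\cdot\nabla u$ in \eqref{eq:green}. Its jet is
$x_l\,j^m\partial_lu+\sN j^mu$, and the terms without a factor $x_l$ give
\[
D\cL_1[\sN j^mu]=b^i[\partial_iu]+\partial_i\big(b^i[\sN j^mu]\big).
\]
Averaging, we see that the trace is $\Pi_1$.

Thus \eqref{eq:hodge} gives $I^i_B=\partial_l\psi^{il}_B+h^i_B$, where $h_B$
is linear in $F_1$. Make the replacements
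\begin{equation}\label{eq:repl}
b^i\to b^i-\partial_l(\psi_B^{il}\Theta^B)-h^i_B\Theta^B,\qquad
\cR\to\cR+\partial_i(h^i_B\Theta^B),
\end{equation}
summed over $B$. They preserve \eqref{eq:green}, because $\psi_B$ is
antisymmetric. The new $b$ is still a form on $(m-1)$-jets, because
$m_0+1\le m-1$. By step 2 it vanishes on the directions of $\theta$.

\medskip\noindent{\bf 4.}
Now let $B$ run over the directions of $\g$ and $R$, and set
$I_B=b[\mathbf v_B]$ with the new $b$. The jet at $x$ of the function
associated with $\mathbf v_B$ is $\mathbf v_B$ plus a vector in the directions
of $\theta$, on which $b$ vanishes. So again
$\partial_iI^i_B=-\cR[\mathbf v_B]$. This time the averages $\av{I_B}$ are
$G$-invariant elements of $\R^d$ and of $\R^d\otimes\mathfrak{so}(d)$, so they
vanish by Lemma \ref{lem:sym}. Apply \eqref{eq:hodge} and \eqref{eq:repl} once
more. After this step $b$ vanishes on all of $T\cM$. By \eqref{eq:green}, so
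does $\cR$.

\medskip\noindent{\bf 5.}
With $\bp=\pi(z)$, define
\[
\cB^i(z)=\beta^i(\bp)+b^i(\bp)[z-\iota(\bp)],
\]
and define $\cQ$ by \eqref{eq:ward}. Since $b$ and $\cR$ vanish on $T\cM$, the
functions $b^i(\bp)[z-\iota(\bp)]$ and $\cR(\bp)[z-\iota(\bp)]$ vanish on
$\cM$ and have differentials $b^i$ and $\cR$ there. Hence (ii) follows from
\eqref{eq:green} and the fact that $\cL_1=0$ on $\cM$.

The form $\cR$ has been obtained from $F_1$ by linear operations at fixed
$\g$: multiplications, derivatives in $\theta$, and $\Delta^{-1}$. The factor
$W'$ commutes with all of them. So (iii) follows from \eqref{eq:F1}.

Both $\cL_0$ and $D\cL_0$ vanish on $\cM_0$. By admissibility,
$\cL\circ\iota$ and $D\cL\circ\iota$ are therefore $O(\e^{1/2})$, together
with their derivatives. The construction of $\beta$, $b$ and $\cR$ loses a
fixed number of derivatives in $\theta$ and at most two in $\g$. This proves
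(i), if $\ell$ is large enough.

Finally, for small $s_0$ the complex values of $\iota$ lie well inside the
domains of holomorphy of $\cL$ and $\pi_0$. All the formulas above then remain
valid, with the same estimates, on the complex domain of admissibility. \qed

\end{document}
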